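\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\kk}{{\mathsf k}}
\renewcommand{\Im}{\mathrm{Im\,}}
\renewcommand{\Re}{\mathrm{Re\,}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Geometric control and impedance bounds on rough domains]
{Geometric control and impedance bounds for waves on $C^{1,\alpha}$ and Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain carrying a wave equation with $C^1$ coefficients. Theorem \ref{T:obs} extends the Bardos--Lebeau--Rauch theorem to boundaries with no curvature bound. The geometric control condition implies interior and boundary observability of Dirichlet waves, in any time exceeding the control time, provided the unobserved part of the boundary is $C^{1,\alpha}$, or $C^1$-Dini, or $C^1$ and convex. The best previous result, due to Burq, Dehman and Le Rousseau, requires a $C^2$ boundary. Theorem \ref{T:imp} shows that on {\em every} bounded Lipschitz domain, solutions of $-\Delta u-k^2u=f$, $\p_\nu u-iku=g$ satisfy
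$$\|\nabla u\|_{L^2(\Omega)}+k\|u\|_{L^2(\Omega)}\le C\big(\|f\|_{L^2(\Omega)}+\|g\|_{L^2(\p\Omega)}\big),\qquad k\ge1 .$$
This is optimal, removes the powers of $k$ from the bound of Spence, and gives exponential decay of waves with an absorbing boundary. Both results come from a Rellich commutator argument with a one-sided multiplier on the scale of the wavelength.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Observability estimates}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded, connected Lipschitz domain with boundary $\Gamma$, surface measure $\sigma$ and outer unit normal $\nu$. Let $G(x)$ be a real positive definite matrix and $\kappa(x)$ a positive function, both $C^1$ on $\R^n$ and constant outside a compact set. We put
$$L=-\kappa^{-1}\dv(G\nabla),\qquad \p_G=\nu\cdot G\nabla,\qquad p(x,\xi)=G(x)\xi\cdot\xi-\kappa(x).$$
This class contains the Laplacian of every $C^1$ metric. Solutions of
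\begin{equation}\label{wave}
\p_t^2u+Lu=0\ \text{ in }\R\times\Omega,\qquad u|_{\R\times\Gamma}=0,
\end{equation}
conserve the energy $\mathcal E(u)=\int_\Omega (G\nabla u\cdot\nabla\bar u+\kappa|\p_tu|^2)\,dx$. We fix an open set $\omega\subset\R^n$ and a relatively open set $\Sigma\subset\Gamma$, with $\omega\cap\Omega$ and $\Sigma$ not both empty. We call
$$K:=\Gamma\setminus(\Sigma\cup\omega)$$
the {\em unobserved boundary}.

The observability problem asks whether $\mathcal E(u)$ is controlled by measurements on $\omega$ and $\Sigma$. By duality this is the problem of exact controllability \cite{Li}. For smooth coefficients and boundary it was solved by Bardos, Lebeau and Rauch \cite{BLR}, following \cite{RT}: it suffices that every billiard ray be observed. This condition is essentially necessary \cite{BG}. Burq \cite{Bu1} lowered the regularity to $C^2$ coefficients and a $C^3$ boundary. Burq, Dehman and Le Rousseau \cite{BDL} reached $C^1$ coefficients and a $C^2$ boundary, on compact manifolds. Piecewise smooth planar domains are treated in \cite{Bu2}, and eigenfunctions of convex $C^{1,1}$ domains in \cite{GL}.

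The law of reflection needs only a continuous normal, so one may ask whether the theorem holds for boundaries between $C^1$ and $C^2$. As far as we know, this has been open for every class $C^{1,\alpha}$, $0<\alpha<1$, even when $L=-\Delta$. The known proofs flatten the boundary. Flattening a $C^{1,\alpha}$ boundary leaves only H\"older coefficients, and for these observability can fail \cite{CZ}. We give a positive answer for the following class.

\begin{definition}\label{D:adm}
A point of $\Gamma$ is {\em admissible} if $\Gamma$ is $C^1$ near it and
\begin{equation}\label{adm}
(y-x)\cdot\nu(x)\le \frac{C\,|y-x|}{\log(1/|y-x|)}
\end{equation}
for all distinct $x,y\in\Gamma$ near it.
\end{definition}

All boundary points of a $C^{1,\alpha}$ domain are admissible. The same is true for $C^1$-Dini domains, since a Dini modulus of continuity is $O(1/\log(1/r))$. It is also true for convex $C^1$ domains, where the left side of \eqref{adm} is nonpositive.

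\begin{definition}\label{D:ray}
An {\em unobserved ray} on an open interval $I$ consists of a Lipschitz curve $x:I\to\overline\Omega\setminus\omega$, a function $\xi:I\to\R^n$ of bounded variation with $p(x(t),\xi(t))=0$ a.e., and a finite measure $\ell\ge0$ carried by $\{t: x(t)\in K\}$, such that
\begin{equation}\label{ray}
dx=\frac{\p_\xi p}{2\kappa}\,dt,\qquad d\xi=-\frac{\p_xp}{2\kappa}\,dt-\nu(x)\,d\ell .
\end{equation}
The {\em geometric control condition} holds in time $T_0$ if there is no unobserved ray on $(0,T_0)$.
\end{definition}

This is the formulation of billiard motion used in the theory of elastic impacts \cite{Sc}. The atoms of $\ell$ are reflections, which are specular because $p=0$. The continuous part of $\ell$ describes gliding. For smooth domains one recovers the condition of \cite{BLR}.

\begin{theorem}\label{T:obs}
Suppose that every point of $K$ is admissible and that the geometric control condition holds in time $T_0$. Then for every $T>T_0$ there is $C$ such that all finite energy solutions of \eqref{wave} satisfy
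\begin{equation}\label{obs}
\mathcal E(u)\le C\int_0^T\Big(\int_{\omega\cap\Omega}|\p_tu|^2\,dx+\int_\Sigma|\p_Gu|^2\,d\sigma\Big)dt .
\end{equation}
\end{theorem}

\begin{remark}
Rough examples arise by perturbing smooth ones. Let $\Sigma=\emptyset$, and let $\Omega_j$ be the images of a $C^1$ domain $\Omega$ under diffeomorphisms tending to the identity in $C^1$. Choose a smooth vector field $X$ with $X\cdot\nu\ge1$ on $\p\Omega_j$ for large $j$. Integrating $d(X(x)\cdot\xi)$ bounds the mass of $\ell$ uniformly. By the theorems of Arzel\`a--Ascoli and Helly, unobserved rays of the $\Omega_j$ then accumulate at an unobserved ray of $\Omega$. So the geometric control condition passes from $\Omega$ to $\Omega_j$ for large $j$.
\end{remark}

\begin{remark}
Inequality \eqref{adm} is used only in section \ref{S:ell}. We do not know whether Theorem \ref{T:obs} holds for all $C^1$ boundaries. We also do not discuss necessity of the condition for rough boundaries, where a ray need not be determined by its initial data.
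\end{remark}

\subsection{Impedance bounds on Lipschitz domains}
Our second result needs no regularity of $\Gamma$ beyond Lipschitz. Let $\beta\in L^\infty(\Gamma)$ be bounded below by a positive constant, and consider the interior impedance problem
\begin{equation}\label{imp}
(L-k^2)u=f\ \text{ in }\Omega,\qquad \p_Gu-ik\beta u=g\ \text{ on }\Gamma .
\end{equation}
It is the basic model problem in the numerical analysis of the Helmholtz equation, where the dependence of the solution on $k$ enters the error bounds. For $L=-\Delta$, a bound uniform in $k$ is known on star-shaped domains \cite{Me,CF} and, by Baskin, Spence and Wunsch \cite{BSW}, on smooth ones. On general Lipschitz domains the best estimate known to us is
$$\|\nabla u\|+k\|u\|\le C\big(k\|f\|+k^{1/2}\|g\|_{L^2(\Gamma)}\big),$$
proved by Spence \cite{Sp} after \cite{EM}. For piecewise smooth domains he obtains the powers $k^{3/4}$ and $k^{1/4}$. In the same way, exponential decay for the associated wave equation is known under star-shapedness assumptions \cite{La} and for smooth boundaries \cite{BLR,LT}.

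We call $L$ {\em nontrapping} if, for some $T_0$, no integral curve of $(2\kappa)^{-1}H_p$ in $\{p=0\}$ stays over $\overline\Omega$ for time $T_0$. The operator $-\Delta$ is nontrapping on every bounded domain.

\begin{theorem}\label{T:imp}
Let $\Omega$ be a bounded, connected Lipschitz domain and let $L$ be nontrapping.
\begin{enumerate}
\item[(i)] For each $k_0>0$ there is $C$ such that for real $k$ with $|k|\ge k_0$, every solution $u\in H^1(\Omega)$ of \eqref{imp} satisfies
\begin{equation}\label{impbound}
\|\nabla u\|_{L^2(\Omega)}+|k|\,\|u\|_{L^2(\Omega)}\le C\big(\|f\|_{L^2(\Omega)}+\|g\|_{L^2(\Gamma)}\big).
\end{equation}
\item[(ii)] There are $C,c>0$ such that finite energy solutions of $\p_t^2u+Lu=0$ with $\p_Gu+\beta\p_tu=0$ on $\Gamma$ satisfy $\mathcal E(u)(t)\le Ce^{-ct}\mathcal E(u)(0)$ for $t\ge0$.
\end{enumerate}
\end{theorem}

For $L=-\Delta$, the functions $\chi(x)e^{ikx_1}$ with $\chi\in C_0^\infty(\Omega)$ show that the order in $k$ cannot be improved.

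Our starting point is the work of Christianson and Toth \cite{CT} on Neumann eigenfunctions near corners. They replace the wave parametrix by a Rellich commutator argument, with multipliers that vary on small $h$-dependent scales and are designed so that the uncontrolled boundary terms cancel. They then study the boundary data through layer potentials of the ambient plane. We combine these two ideas. We extend the solution by zero, so that the boundary enters as a layer source, and commute with a multiplier acting on the scale $h$. The new point is the choice of multiplier: its kernel is supported in a cone, while its symbol is real near the characteristic set. The boundary term then becomes a bounded quadratic form in the Cauchy data (section \ref{S:comm}), and the boundary is never flattened.

In section \ref{S:prop} we evaluate this form at admissible points, obtain the transport equation of G\'erard and Leichtnam \cite{GL}, and extract a ray from it. The plan of passing from such an equation to a possibly non-unique ray is that of \cite{BDL}. Here this step is carried out with a theorem of Smirnov. Theorems \ref{T:obs} and \ref{T:imp} are deduced in sections \ref{S:obs} and \ref{S:imp}. One lemma is deferred to section \ref{S:ell}.

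Norms without subscript are $L^2$ norms. Pairings $\langle\cdot,\cdot\rangle$ are taken with Lebesgue measure and are linear in the first entry. We write $\check b(z)=(2\pi)^{-n}\int e^{iz\cdot\xi}b(\xi)\,d\xi$, $\langle z\rangle=(1+|z|^2)^{1/2}$ and $H_p=\p_\xi p\cdot\p_x-\p_xp\cdot\p_\xi$.

\section{One-sided commutators at a Lipschitz boundary}\label{S:comm}

The idea is easiest to see for $P=-h^2\Delta-1$ above a Lipschitz graph. The zero extension $w$ of a solution satisfies $Pw=hF$, where $F$ is a layer on $\Gamma$ whose densities are the Cauchy data. For any multiplier $A$,
$$h^{-1}\langle[A,P]w,w\rangle=\langle F,A^*w\rangle-\langle Aw,F\rangle .$$
Sobolev restriction bounds each term on the right only by $h^{-1/2}$. Suppose, however, that $A$ is convolution with a kernel supported in a narrow upward cone. Then $Aw=0$ on $\Gamma$, and the right side equals $\langle F,(A^*-A)w\rangle$. If in addition the symbol of $A$ is real near $|\xi|=1$, then $A^*-A$ is divisible by $P$. This replaces $w$ by $hF$, and the extra factor $h$ is exactly what is needed for a bound by the $L^2$ norm of the Cauchy data.

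\subsection{Zero extensions and their defect measures}
Let $P=-h^2\dv(G\nabla)-\kappa$, let $I$ be a bounded open interval, and let $h\to0$ along a sequence. We consider $v=v_h\in C^1(\bar I;H^1(\Omega))$ such that, uniformly in $t$,
\begin{equation}\label{H1}
\begin{gathered}
\int_\Omega\kappa|v|^2dx=1,\qquad \|h\nabla v\|=O(1),\qquad \|\p_tv\|=O(h^{-1/4}),\\
\|Pv-2ih\kappa\,\p_tv\|_{L^2(\Omega)}=o(h).
\end{gathered}
\end{equation}
We also assume that
\begin{equation}\label{H2}
\phi=(\phi_0,\phi_1):=(v|_\Gamma,\ h\p_Gv)\ \text{ is bounded in }L^2(I\times\Gamma).
\end{equation}
Let $w$ be the extension of $v$ by zero. By Green's formula,
\begin{equation}\label{jump}
Pw=hf+hF,\qquad \langle F,\Psi\rangle=\int_\Gamma\big(\phi_1\overline\Psi-\phi_0\,\overline{h\p_G\Psi}\big)d\sigma ,
\end{equation}
where $f=h^{-1}{\bf 1}_\Omega Pv=2i\kappa\p_tw+o(1)_{L^2}$. In particular $\|f\|=O(h^{-1/4})$.

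An operator has {\em profile} $\kk$ if its Schwartz kernel is $h^{-n}\kk(x,(x-y)/h)$. Put $\|\kk\|_*=\sup\langle z\rangle^{n+1}|\kk(x,z)|$. Since $\sigma(B(x,r))\le Cr^{n-1}$, Schur's test bounds the norm of this operator by
\begin{equation}\label{schur}
C\|\kk\|_*,\qquad Ch^{-1/2}\|\kk\|_*,\qquad Ch^{-1}\|\kk\|_*
\end{equation}
as a map $L^2(\R^n)\to L^2(\R^n)$, $L^2(\R^n)\to L^2(\Gamma)$ and $L^2(\Gamma)\to L^2(\Gamma)$ respectively.

A {\em symbol} is a continuous, compactly supported map $(t,x)\mapsto a(t,x,\cdot)$ from $I\times\R^n$ to the Schwartz space $\mathcal S(\R^n)$. We let $\Op(a)$ be the operator with profile $\check a(t,x,z)$.

\begin{lemma}\label{L:calc}
Let $a=\chi(t,x)b(\xi)$, with $\chi\in C_0^\infty(I\times\R^n)$ real and $b\in\mathcal S$, and let $A=\Op(a)$. Let $q$ be a symbol such that $\nabla_xq$ is also a symbol. Then, uniformly in $t$,
$$h^{-1}[A,P]=i\Op(H_pa)+o(1)_{L^2\to L^2},$$
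$$A^*=\Op(\bar a)+hE_1,\qquad \Op(q)P=\Op(qp)+hE_2,$$
where the profiles of $E_j$ and $h\nabla E_j$ are bounded in $\|\cdot\|_*$.
\end{lemma}

\begin{proof}
Put $\rho=\check b$ and $y=x-hz$. Subscripts denote derivatives in $z$, and repeated indices are summed. The kernels of $AP$ and $PA$ are obtained by applying $P$ to the kernel of $A$ in $y$ and in $x$. So $[A,P]$ has profile
\begin{multline*}
\chi\Big[\big(G^{jl}(x)-G^{jl}(y)\big)\rho_{jl}+h\big(\p_jG^{jl}(x)+\p_jG^{jl}(y)\big)\rho_l+\big(\kappa(x)-\kappa(y)\big)\rho\Big]\\
+2hG^{jl}\p_j\chi\,\rho_l+O(h^2).
\end{multline*}
Since $\nabla G$ and $\nabla\kappa$ are uniformly continuous, this profile divided by $h$ converges in $\|\cdot\|_*$ to
$$\chi\big[\p_mG^{jl}\,(z_m\rho)_{jl}+\p_m\kappa\,z_m\rho\big]+2G^{jl}\p_j\chi\,\rho_l ,$$
whose Fourier transform is $iH_pa$. The profiles of $hE_1$ and $hE_2$ are $(\chi(y)-\chi(x))\bar\rho(-z)$ and
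$$\big(G^{jl}(x)-G^{jl}(y)\big)\check q_{jl}+h\,\p_jG^{jl}(y)\,\check q_l+\big(\kappa(x)-\kappa(y)\big)\check q .$$
Both are $O(h)$, and they remain so after applying $h\nabla_x$ with $y$ fixed.
\end{proof}

After passing to a subsequence, there is a finite measure $\mu\ge0$ on $I\times\R^{2n}$ such that
\begin{equation}\label{mu}
\int_I\langle\Op(a)w,w\rangle\,dt\to\int a\,d\mu .
\end{equation}
This is the usual semiclassical defect measure \cite[Ch.~5]{Zw}, with $t$ as a parameter. The convergence extends from $C_0^\infty$ to all symbols by \eqref{schur}. For $a$ as in Lemma \ref{L:calc}, \eqref{jump} and \eqref{schur} give
$$\langle\Op(ap)w,w\rangle=h\langle f+F,A^*w\rangle+O(h)=O(h^{1/2}).$$
So $\mu$ is supported in $\{x\in\overline\Omega,\ p=0\}$.

Extension by zero is bounded on $H^{1/4}$ of a Lipschitz domain \cite[Ch.~3]{Mc}. By interpolation, $\|w\|_{H^{1/4}(\R^n)}=O(h^{-1/4})$. Hence the mass of $w$ at frequencies above $r/h$ is $O(r^{-1/2})$, and no mass is lost at infinity:
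\begin{equation}\label{mass}
\int\chi(t)\kappa(x)\,d\mu=\int\chi\,dt,\qquad\chi\in C_0^\infty(I).
\end{equation}

\subsection{One-sided symbols}
Fix $R$ so that $p\ge1$ when $|\xi|\ge R/2$. A {\em patch} is an open set $U$ such that, in suitable orthonormal coordinates,
$$\Omega\cap U=\{x_n>\gamma(x')\}\cap U,$$
where $\gamma$ is Lipschitz on $\R^{n-1}$ with some constant $M_0$. Balls contained in $\Omega$ are patches. We call $b\in\mathcal S$ {\em one-sided} for $U$ if
$$\supp\check b\subset\mathcal C:=\{z_n>M_0|z'|\}\qquad\text{and}\qquad b(\xi)\in\R\ \text{ for }|\xi|\le R .$$

\begin{lemma}\label{L:dense}
The one-sided functions are dense in the real space $C^1(\{|\xi|\le R\})$.
\end{lemma}

\begin{proof}
The class is stable under multiplication by real polynomials. So it is enough to find one member that is positive for $|\xi|\le R$. Choose a nonzero $\theta\ge0$ in $C_0^\infty((R^2,R^2+1))$ and put
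$$M(\zeta)=\int\theta(r)\exp\big(-\sqrt{r-\zeta^2}\,\big)\,dr,\qquad \Im\zeta<0,$$
with the principal square root. The real part of the root increases with $r$ and equals $|\Im\zeta|$ at $r=0$. Thus $M$ is holomorphic and $|M(\zeta)|\le e^{\Im\zeta}$. By the Paley--Wiener theorem, its boundary value is the Fourier transform of a distribution supported in $[1,\infty)$. For real $\zeta$,
$$M(\zeta)=\int\theta(r+\zeta^2)\exp\big(-\sqrt{r+i0\sgn\zeta}\,\big)\,dr .$$
When $|\zeta|\le R$ only $r>0$ contributes, and $M(\zeta)>0$. The same formula shows that $M$ is smooth on $\R$ with polynomially bounded derivatives.

Let $\rho_0\ge0$ be a nonzero even test function supported in $B(0,\epsilon)$. Then $b(\xi)=M(\xi_n)\hat\rho_0(\xi)$ lies in $\mathcal S$, and $\check b$ is supported within distance $\epsilon$ of $\{z'=0,\ z_n\ge1\}$. For small $\epsilon$ this set lies in $\mathcal C$, and $b>0$ for $|\xi|\le R$.
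\end{proof}

\subsection{The Rellich identity}

\begin{proposition}\label{P:rellich}
Let $U$ be a patch and $a=\chi(t,x)b(\xi)$, where $\chi\in C_0^\infty(I\times U)$ is real and $b$ is one-sided for $U$. Let $q=(\Im a)/p$, taken to be $0$ for $|\xi|\le R$. Then
\begin{equation}\label{rellich}
\int\big(\kappa\,\p_ta+\tfrac12H_pa\big)\,d\mu=\lim_{h\to0}\ h\int_I\langle F,\Op(q)F\rangle\,dt .
\end{equation}
Both sides vanish if $\phi\to0$ in $L^2(I\times(\Gamma\cap U))$.
\end{proposition}

\begin{proof}
Let $A=\Op(a)$. By \eqref{jump},
\begin{equation}\label{comm}
h^{-1}\langle[A,P]w,w\rangle=\big(\langle f,A^*w\rangle-\langle Aw,f\rangle\big)+\big(\langle F,A^*w\rangle-\langle Aw,F\rangle\big).
\end{equation}
We integrate over $I$. By Lemma \ref{L:calc}, the left side tends to $i\int H_pa\,d\mu$. Since $[A,\kappa]=O(h)$ and $h\|\p_tw\|\to0$, the first bracket on the right is
$$2i\big(\p_t\langle\kappa Aw,w\rangle-\langle\Op(\kappa\p_ta)w,w\rangle\big)+o(1).$$
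Its integral tends to $-2i\int\kappa\,\p_ta\,d\mu$.

For the second bracket, write $Aw(x)=\chi(t,x)\int\check b(z)w(x-hz)\,dz$. If $x\in\Gamma$ is in the support of $\chi$ and $z\in\mathcal C$, then $x-hz$ lies below the graph of $\gamma$. So $w(x-hz)=0$ unless $x-hz\notin U$, which forces $|z|\ge c/h$. The same holds with $\nabla\check b$ in place of $\check b$. Hence $Aw$ and $\nabla Aw$ are $O(h^\infty)$ on $\Gamma$, and up to a negligible error the second bracket is $\langle F,(A^*-A)w\rangle$.

Now $q$ and $\nabla_xq$ are symbols, and $\bar a-a=-2iqp$. Lemma \ref{L:calc} and \eqref{jump} give
$$(A^*-A)w=-2ih\Op(q)F-2ih\Op(q)f+h(E_1+2iE_2)w .$$
By the second bound in \eqref{schur}, the last two terms contribute at most $Ch^{1/2}\|\phi\|_{L^2(\Gamma)}(\|f\|+\|w\|)$ to the pairing with $F$. The integral of this over $I$ is $O(h^{1/4})$. The first term contributes $2ih\langle F,\Op(q)F\rangle$, and \eqref{rellich} follows.

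Finally, apply the third bound in \eqref{schur} to the kernel of $\Op(q)$ and to its derivatives $h\nabla_x$, $h\nabla_y$ and $h^2\nabla_x\nabla_y$. This gives
$$h\,|\langle F,\Op(q)F\rangle|\le C\|\phi\|_{L^2(\Gamma\cap U)}\|\phi\|_{L^2(\Gamma)},$$
which proves the last assertion.
\end{proof}

\section{Propagation of mass along rays}\label{S:prop}

Both theorems will be reduced to the following statement.

\begin{proposition}\label{P:ray}
Let $v$ satisfy \eqref{H1} and \eqref{H2}, with $v\to0$ in $L^2(I\times(\omega\cap\Omega))$ and $\phi\to0$ in $L^2(I\times\Sigma)$. If $K\ne\emptyset$, assume also that $\phi_0=0$ and that every point of $K$ is admissible. Then there is an unobserved ray on $(t_0,t_1)$ whenever $[t_0,t_1]\subset I$.
\end{proposition}

\subsection{The transport equation}
We first show that there is a finite measure $m\ge0$, carried by $\{x\in\Gamma\setminus\Sigma,\ |\xi|\le R\}$ and by points near which $\Gamma$ is $C^1$, such that
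\begin{equation}\label{transport}
\int\big(\kappa\,\p_ta+\tfrac12H_pa\big)\,d\mu=\int\nu(x)\cdot\p_\xi a\ dm,\qquad a\in C_0^\infty(I\times\R^{2n}).
\end{equation}
It suffices to do this over a neighbourhood $U$ of each $x_0\in\overline\Omega$. Indeed, the right side involves no derivatives in $x$, so local measures $m_j$ can be glued as $\sum\chi_j(x)m_j$ with a partition of unity.

Once $m$ is given, both sides are continuous for the $C^1$ norm on $\{|\xi|\le R\}$. Finite sums of products $\chi(t,x)b(\xi)$ are dense for this norm. When $U$ is a patch, Lemma \ref{L:dense} therefore allows us to assume that $a$ is as in Proposition \ref{P:rellich}.

\subsubsection{Analysis away from the unobserved boundary}
If $x_0\in\omega$, take $U=\omega$, over which $\mu=0$. If $x_0\in\Omega\cup\Sigma$, take a patch with $U\cap\Gamma\subset\Sigma$ and use the last assertion of Proposition \ref{P:rellich}. In both cases \eqref{transport} holds over $U$ with $m=0$.

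\subsubsection{Analysis near the unobserved boundary}
Let $x_0\in K$. Choose a small cylindrical patch $U$ in which \eqref{adm} holds and $\Gamma\cap U$ is the graph of $\gamma$ over a ball $V$, with $\gamma\in C^1(\overline V)$. For $x'\in V$ write
$$x=(x',\gamma(x')),\qquad N=(-\nabla\gamma(x'),1)=-|N|\,\nu(x),\qquad \psi(t,x')=|N|\,\phi_1(t,x),$$
and put $\psi=0$ outside $V$. The functions $\psi$ are bounded in $L^2(I\times\R^{n-1})$. Along a subsequence they have a finite defect measure $\mu^\flat$ in the variables $(t,x',\eta)$, defined as in \eqref{mu} in dimension $n-1$. It vanishes over $\Sigma$.

We now compute the right side of \eqref{rellich}. The part of $F=\phi_1\sigma$ outside $U$ contributes $O(h^\infty)$. What remains is the integral over $I$ of
$$h^{1-n}\iint\psi(x')\,\overline{\check q\Big(t,x,\frac{x'-y'}h,\frac{\gamma(x')-\gamma(y')}h\Big)\psi(y')}\,dx'dy' .$$
With $z'=(x'-y')/h$, the last argument of $\check q$ tends to $\nabla\gamma(x')\cdot z'$, uniformly for bounded $z'$. By the rapid decay of $\check q$ and Schur's test, we may replace it by this limit. The substitution $\xi=(\eta,0)+sN$ has Jacobian $1$. It shows that $\check q(t,x,z',\nabla\gamma\cdot z')$ is the inverse Fourier transform in $\eta$ of the real symbol
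$$q^\flat(t,x',\eta)=\frac1{2\pi}\int_\R q\big(t,x,(\eta,0)+sN\big)\,ds .$$
Therefore
\begin{equation}\label{flat}
\int\big(\kappa\,\p_ta+\tfrac12H_pa\big)\,d\mu=\int q^\flat\,d\mu^\flat .
\end{equation}

Factor $p(x,(\eta,0)+sN)=(GN\cdot N)(s-s_+)(s-s_-)$. We call $(x',\eta)\in V\times\R^{n-1}$ {\em elliptic} if the roots $s_\pm$ are not real. The next lemma is proved in section \ref{S:ell}.

\begin{lemma}\label{L:ell}
The measure $\mu^\flat$ vanishes on the elliptic set.
\end{lemma}

Suppose then that $s_-\le s_+$ are real, and put $\xi_\pm=(\eta,0)+s_\pm N$. Since $N\cdot z>0$ on $\mathcal C$, the function $s\mapsto b((\eta,0)+sN)$ is bounded and holomorphic in the lower half-plane. If $s_-<s_+$, the residue theorem gives
$$\mathrm{p.v.}\int_\R\frac{b((\eta,0)+sN)}{(s-s_+)(s-s_-)}\,ds=-\pi i\,\frac{b(\xi_+)-b(\xi_-)}{s_+-s_-}.$$
The last quotient is real. Taking imaginary parts and using $N=-|N|\nu$, we find
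\begin{equation}\label{residue}
q^\flat=\frac{|N|}{2\,GN\cdot N}\int_0^1(\nu\cdot\p_\xi a)\big(t,x,\xi_-+r(\xi_+-\xi_-)\big)\,dr .
\end{equation}
The case of a double root follows by letting $s_-\to s_+$ with the numerator fixed, because $\Im b$ vanishes near the roots.

Restrict $\mu^\flat$ to the non-elliptic points over $V$, and let $m$ be the image of $\frac{|N|}{2GN\cdot N}\,d\mu^\flat\,dr$ under
$$(t,x',\eta,r)\mapsto\big(t,x,\xi_-+r(\xi_+-\xi_-)\big),\qquad 0\le r\le1 .$$
This measure does not depend on $a$ and has the required properties. By \eqref{flat}, Lemma \ref{L:ell} and \eqref{residue}, it satisfies \eqref{transport} over $U$.

\subsection{Proof of Proposition \ref{P:ray}}
We use the following theorem of Smirnov \cite[Theorem C]{Sm}. For an oriented curve $c$ of finite length, let $[c]$ be its unit tangent times arclength. If $\mathbf J$ is a finite vector measure on Euclidean space whose divergence is a finite measure, then
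$$\mathbf J=\mathbf J_0+\int[c]\,d\pi(c),$$
where $\dv\mathbf J_0=0$ and $\pi$ is a measure on simple oriented curves of finite length. Moreover there is no cancellation:
$$|\mathbf J|=|\mathbf J_0|+\int|[c]|\,d\pi,\qquad|\dv\mathbf J|=\int|\dv[c]|\,d\pi .$$

Let $\Lambda=\kappa\mu+m$, let $\tau\in[0,1]$ be the density of $\kappa\mu$ with respect to $\Lambda$, and put
$$Z=\tau\Big(1,\frac{\p_\xi p}{2\kappa},-\frac{\p_xp}{2\kappa}\Big)+(1-\tau)\,(0,0,-\nu).$$
Almost everywhere for $\Lambda$, $|Z|$ lies between two positive constants and
\begin{equation}\label{where}
\tau>0\ \Longrightarrow\ p=0,\ x\in\overline\Omega\setminus\omega;\qquad\quad\tau<1\ \Longrightarrow\ x\in\Gamma\setminus\Sigma .
\end{equation}
Equation \eqref{transport} says that $\dv(Z\Lambda)=0$ in $I\times\R^{2n}$.

Choose $\chi\in C_0^\infty(I)$ equal to $1$ on $[t_0,t_1]$ and monotone on each side of this interval. Then $\mathbf J=\chi(t)Z\Lambda$ has divergence $\chi'\kappa\mu$, which is nonzero by \eqref{mass}. So $\pi\neq0$. By the absence of cancellation, $\pi$-almost every curve starts where $\chi'>0$ and ends where $\chi'<0$. Moreover, at almost every one of its points, it has tangent $Z/|Z|$ and satisfies \eqref{where}. Fix such a curve $(t(s),x(s),\xi(s))$, parametrized on a compact interval so that
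\begin{equation}\label{curve}
t'=\tau,\qquad x'=\tau\frac{\p_\xi p}{2\kappa},\qquad\xi'=-\tau\frac{\p_xp}{2\kappa}-(1-\tau)\nu(x)\qquad\text{a.e.}
\end{equation}

For $t\in(t_0,t_1)$, let $s(t)$ be the first parameter with $t(s)=t$, and set $X(t)=x(s(t))$ and $\Xi(t)=\xi(s(t))$. The image of $\tau\,ds$ under $s\mapsto t(s)$ is $dt$. Let $\ell$ be the image of $(1-\tau)\,ds$, restricted to $(t_0,t_1)$.

Since $|x'|\le Ct'$, the curve $X$ is Lipschitz and $X(t(s))=x(s)$. Also $\Xi(t(s))=\xi(s)$ outside the countably many intervals on which $t(s)$ is constant, and these are null for $\tau\,ds$. Integrating \eqref{curve} between any two values of $s(t)$ now shows that $(X,\Xi,\ell)$ satisfies \eqref{ray}.

By \eqref{where}, $p(X,\Xi)=0$ and $X\in\overline\Omega\setminus\omega$ for almost all $t$. The second property holds for all $t$ by continuity. Finally, $\ell$ is carried by the times at which $X\in\Gamma\setminus\Sigma$, and at these times $X\in K$. \qed

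\section{Observability: Proof of Theorem \ref{T:obs}}\label{S:obs}

Write solutions of \eqref{wave} as $(u,\p_tu)=e^{-it\mathcal A}\bu$. The operator $\mathcal A$ is self-adjoint on $H_0^1\times L^2$ with the norm $\|\bu\|^2=\mathcal E(u)$. Its eigenvalues are $\pm\lambda_j$, where the $\lambda_j^2$ are the Dirichlet eigenvalues of $L$. Let $\mathcal X_{k,W}$ be its spectral subspace for $[k-W,k+W]$. Put
$$y(t)=\big(\p_tu(t)|_{\omega\cap\Omega},\ \p_Gu(t)|_\Sigma\big)\in L^2(\omega\cap\Omega)\times L^2(\Sigma).$$
At first $\bu$ is a finite sum of eigenvectors.

\subsection{Decomposition into spectral windows}
We recall the Rellich--Ne\v cas inequality \cite[Ch.~5]{Ne}, \cite[Ch.~4]{Mc}. If $v\in H_0^1(\Omega)$ and $Lv\in L^2(\Omega)$, then $\p_Gv\in L^2(\Gamma)$ and
$$c\,\|\p_Gv\|^2_{L^2(\Gamma)}\le-2\Re\int_\Omega\kappa\,Lv\ X\cdot\nabla\bar v\,dx+C\|\nabla v\|^2,$$
where $X$ is a smooth vector field with $X\cdot\nu\ge1$ a.e. Writing $Lv=(L-k^2)v+k^2v$ and integrating the last term by parts, we get
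$$\|\p_Gv\|^2_{L^2(\Gamma)}\le C\big(\|\nabla v\|^2+k^2\|v\|^2+\|(L-k^2)v\|\,\|\nabla v\|\big).$$
Hence $\|y(0)\|\le C\|\bu\|$ for $\bu\in\mathcal X_{k,1}$, uniformly in $k\in\R$.

Let $\vartheta\in C_0^\infty((-1,1))$ be even and nonnegative, with $\int\vartheta^2=1$. For $k\in\R$ put
$$\bu_k=W^{-1/2}\vartheta\big((\mathcal A-k)/W\big)\bu\in\mathcal X_{k,W},$$
so that $\int\|\bu_k\|^2dk=\|\bu\|^2$. The observation of $\bu_k$ is
$$y_k(t)=\frac{W^{1/2}}{2\pi}\int e^{isk}\hat\vartheta(Ws)\,y(t+s)\,ds .$$
Plancherel's theorem in $k$ gives
\begin{equation}\label{planch}
\int\|y_k(t)\|^2dk=\int\varrho_W(s)\|y(t+s)\|^2ds,\qquad\varrho_W(s):=\frac W{2\pi}|\hat\vartheta(Ws)|^2,
\end{equation}
and $\int\varrho_W=1$. Taking $W=1$ and using $\varrho_1(0)>0$, we obtain
\begin{equation}\label{hidden}
\int_t^{t+1}\|y(s)\|^2ds\le C\|\bu\|^2,\qquad t\in\R .
\end{equation}
This bound also holds with $\Gamma$ in place of $\Sigma$. It defines $y$ for all finite energy data.

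\subsection{High frequencies}

\begin{lemma}\label{L:window}
Let $I$ be a bounded open interval of length greater than $T_0$. There is $c>0$ with the following property. For every $W\ge1$ there is $k_W$ such that
$$\int_I\|y\|^2dt\ge c\|\bu\|^2\qquad\text{for }\ \bu\in\mathcal X_{k,W},\quad |k|\ge k_W .$$
\end{lemma}

\begin{proof}
If not, there is a sequence of triples $(W,k,\bu)$ with $\bu\in\mathcal X_{k,W}$, $|k|\ge W^4$, $|k|\to\infty$ and $\int_I\|y\|^2=o(\|\bu\|^2)$. After complex conjugation we may assume $k>0$. Then $u(t)=e^{-itQ}u(0)$, where $Q$ is the square root of the Dirichlet realization of $L$.

Put $h=1/k$ and $v=h^{-1}e^{it/h}u$, normalized by $\int\kappa|v|^2=1$. Then $\|\bu\|^2\to2$ and $\|h\nabla v\|=O(1)$. We have
$$ih\p_tv=(hQ-1)v,\qquad Pv-2ih\kappa\p_tv=\kappa(hQ-1)^2v ,$$
and $|hQ-1|\le h^{3/4}$ on the window. So \eqref{H1} holds. Next, $\phi_0=0$ and $\phi_1=e^{it/h}\p_Gu$, so \eqref{H2} follows from \eqref{hidden}. Finally, $v=ie^{it/h}\p_tu+O(h^{3/4})_{L^2}$.

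Thus $v\to0$ on $I\times(\omega\cap\Omega)$ and $\phi\to0$ on $I\times\Sigma$. Proposition \ref{P:ray} gives an unobserved ray on an interval of length $T_0$, contrary to the hypothesis.
\end{proof}

Given $T>T_0$, choose $I$ as in the lemma with $\bar I\subset(0,T)$. If $\bu$ is orthogonal to $\mathcal X_{0,k_W+W}$, then $\bu_k=0$ for $|k|<k_W$. Applying the lemma to each $\bu_k$ and using \eqref{planch}, we get
$$c\|\bu\|^2\le\int({\bf 1}_I*\varrho_W)(t)\,\|y(t)\|^2dt\le\int_0^T\|y\|^2dt+\frac CW\|\bu\|^2 .$$
Here we used \eqref{hidden} and the bound ${\bf 1}_I*\varrho_W\le CW^{-1}\langle t\rangle^{-2}$ outside $(0,T)$. Since $c$ does not depend on $W$, we can fix $W$ so large that the last term is absorbed. If $\Pi$ is the finite rank projection onto $\mathcal X_{0,k_W+W}$, it follows that for all finite energy data
\begin{equation}\label{relaxed}
\|\bu\|\le C\|y\|_{L^2(0,T)}+C\|\Pi\bu\| .
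\end{equation}

\subsection{Low frequencies}
We remove the last term by the compactness argument of \cite{BLR}. Let $\mathcal N_T$ be the space of data for which $y=0$ on $(0,T)$. By \eqref{relaxed} it is finite dimensional for every $T>T_0$, and it decreases with $T$. So it is equal to a fixed space $\mathcal N\supset\mathcal N_T$ for all times in some open subinterval of $(T_0,T)$.

The space $\mathcal N$ is invariant under $e^{-is\mathcal A}$ for small $s>0$. If it were nonzero, it would contain an eigenvector of $\mathcal A$. We would then have a Dirichlet eigenfunction that vanishes on $\omega\cap\Omega$ and has zero Cauchy data on $\Sigma$. After extension by zero across $\Sigma$, this contradicts unique continuation for elliptic operators with Lipschitz principal coefficients \cite[\S17.2]{Ho}. Hence $\mathcal N_T=0$.

If \eqref{obs} failed, there would be unit vectors $\bu$ with $y\to0$ in $L^2(0,T)$. Any weak limit of these lies in $\mathcal N_T=0$, so $\Pi\bu\to0$. This contradicts \eqref{relaxed}. \qed

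\section{Impedance bounds: Proof of Theorem \ref{T:imp}}\label{S:imp}

\subsection{The Helmholtz estimate}
The weak form of \eqref{imp} is
$$B_k(u,\Psi):=\int_\Omega\big(G\nabla u\cdot\nabla\overline\Psi-k^2\kappa u\overline\Psi\big)-ik\int_\Gamma\beta u\overline\Psi=\int_\Omega\kappa f\overline\Psi+\int_\Gamma g\overline\Psi .$$
Let $\delta=\|f\|+\|g\|_{L^2(\Gamma)}$. Take $\Psi=u$. For $|k|\ge k_0$, the imaginary and real parts give
\begin{equation}\label{energy}
k^2\|u\|^2_{L^2(\Gamma)}\le C\big(\delta\,|k|\,\|u\|+\delta^2\big),\qquad\|\nabla u\|\le C\big(|k|\,\|u\|+\delta\big).
\end{equation}
So if \eqref{impbound} fails, there is a sequence of solutions with $k^2\int\kappa|u|^2=1$ and $\delta\to0$. By \eqref{energy} and the boundary condition, $\|\nabla u\|$ is bounded, and both $ku$ and $\p_Gu$ tend to $0$ in $L^2(\Gamma)$.

If $k$ stays bounded along a subsequence, then a further subsequence of the $u$ converges in $L^2(\Omega)$ to a nonzero solution of the homogeneous equation with zero Cauchy data. This is impossible by unique continuation.

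If $|k|\to\infty$, put $h=1/|k|$ and $v=|k|u$, regarded as constant in $t$ on an interval $I$ of length greater than $T_0$. Then $Pv=h\kappa f=o(h)$, and $\phi=(|k|u,\p_Gu)\to0$ on all of $\Gamma$. Apply Proposition \ref{P:ray} with $\omega=\emptyset$ and $\Sigma=\Gamma$. Since $K=\emptyset$, the resulting ray has $\ell=0$. It is an integral curve of $(2\kappa)^{-1}H_p$ that stays over $\overline\Omega$ for time $T_0$. This contradiction proves (i). By the Fredholm alternative, \eqref{imp} is also uniquely solvable for real $k\ne0$.

\subsection{Energy decay}
On the energy space $(H^1(\Omega)/\C)\times L^2(\Omega)$, let $\mathcal G(u,v)=(v,-Lu)$, with domain given by $v\in H^1$, $Lu\in L^2$ and $\p_Gu+\beta v=0$. By Green's formula and the Lax--Milgram lemma, $\mathcal G$ generates a contraction semigroup. Its resolvent is compact, since $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$ and in $L^2(\Gamma)$. By the Gearhart--Pr\"uss theorem \cite{Pr}, the semigroup decays exponentially if $(\mathcal G+ik)^{-1}$ exists and is bounded uniformly in $k\in\R$.

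If $\mathcal G(u,v)=0$, then $v$ is constant and $v\int_\Gamma\beta=-\int_\Gamma\p_Gu=0$. So $v=0$ and $u$ is constant. The resolvent is therefore bounded for $|k|\le k_0$, for some $k_0>0$.

For $|k|\ge k_0$, give $H^1(\Omega)$ the norm $\|\nabla u\|+|k|\|u\|$, and let $\mathcal F$ be an antilinear functional of norm $1$. The form $B_k+2k^2\langle\kappa\,\cdot,\cdot\rangle$ is uniformly coercive, so it represents $\mathcal F$ by some $u_1$ of norm $O(1)$. If $B_k(\tilde u,\cdot)=\mathcal F$, then $\tilde u-u_1$ solves \eqref{imp} with $f=2k^2u_1$ and $g=0$. By (i), $\tilde u$ has norm $O(|k|)$.

Now let $(\mathcal G+ik)(u,v)=(a,b)$, with the representative of $a$ chosen so that $v+iku=a$. Then $\tilde u=u-a/(ik)$ satisfies $v=-ik\tilde u$ and
$$B_k(\tilde u,\Psi)=-\frac1{ik}\int_\Omega G\nabla a\cdot\nabla\overline\Psi-\int_\Omega\kappa b\overline\Psi .$$
This functional has norm at most $C|k|^{-1}(\|\nabla a\|+\|b\|)$. Hence $\|\nabla u\|+\|v\|\le C(\|\nabla a\|+\|b\|)$. Since the spectrum of $\mathcal G$ consists of eigenvalues, this proves (ii). \qed

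\section{Estimates for elliptic mass}\label{S:ell}

It remains to prove Lemma \ref{L:ell}. We test \eqref{jump} against a packet of evanescent waves for the frozen coefficients. Such waves grow exponentially below the tangent plane. We will cut them off at distance $O(h\log(1/h))$, and within this distance \eqref{adm} lets $\Omega$ reach only $O(h)$ below that plane.

\subsection{Evanescent test functions}
Fix an elliptic point $(x_0',\eta_0)$. The root $s(x',\eta)$ with positive imaginary part is simple. So there are $\epsilon,c>0$ and a neighbourhood $V_0\Subset V$ of $x_0'$ such that, for $x'\in V_0$, this root is holomorphic in the complex ball $|\eta-\eta_0|<3\epsilon$ and satisfies $\Im s\ge c$ and $|s|\le1/c$ there.

Choose $\theta\ge0$ in $C_0^\infty(B(\eta_0,\epsilon))$ with $\theta(\eta_0)=1$. We modify it by the construction of Ehrenpreis (cf.\ \cite[\S1.4]{Ho}). Let $J=\lceil\log(1/h)\rceil$. Take a fixed smooth even probability density on the unit ball of $\R^{n-1}$, rescale it to the ball of radius $\epsilon/J$, and let $\theta_h$ be the convolution of $\theta$ with $J$ copies of it. Then $\theta_h$ is supported in $B(\eta_0,2\epsilon)$. Putting at most one derivative on each copy gives
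\begin{equation}\label{ehr}
|\p^\alpha\theta_h|\le C(CJ)^{|\alpha|},\qquad|\alpha|\le J .
\end{equation}
The $J$-fold convolution has mean zero and variance $O(1/J)$, so $\theta_h\to\theta$ in $C_0^\infty$.

For $x=(x',\gamma(x'))$ with $x'\in V_0$, write $d=N(x')\cdot z$ and define
$$\Phi_x(z)=(2\pi)^{1-n}\int e^{iz'\cdot\eta+is(x',\eta)d}\,\theta_h(\eta)\,d\eta .$$
By the choice of $s$, we have $p(x,D_z)\Phi_x=0$.

Fix $D>0$ and suppose $d\ge-D$. By Cauchy's estimates, the $l$-th derivative of $e^{isd}$ in any one variable $\eta_j$ is at most $C_D\,l!\,\epsilon^{-l}e^{-cd}$ on $B(\eta_0,2\epsilon)$. The same bound holds with the factors produced by two derivatives in $z$. We integrate by parts in the variable $\eta_j$ for which $|z_j|$ is largest, either a fixed number $l$ of times, or $J$ times using \eqref{ehr}. For $|\alpha|\le2$ this gives
$$|\p^\alpha\Phi_x(z)|\le C_{l,D}\langle z'\rangle^{-l}e^{-cd},\qquad|\p^\alpha\Phi_x(z)|\le C_D\big(C_0J/|z'|\big)^J,$$
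with $C_0$ independent of $D$.

Since $|z|\le C(|z'|+|d|)$, there is $C_1$ independent of $D$ such that, for small $h$, the inequality $|z|\ge C_1J$ forces $|z'|\ge3C_0J$ or $cd\ge J$. As $e^{-J}\le h$, we conclude that for $d\ge-D$ and $|\alpha|\le2$,
\begin{equation}\label{decay}
|\p^\alpha\Phi_x(z)|\le C_{l,D}\langle z\rangle^{-l},\qquad\text{and}\qquad|\p^\alpha\Phi_x(z)|\le C_D\,h\quad\text{if }|z|\ge C_1J .
\end{equation}

We now choose $D$. Suppose that $y=x+hz\in\overline\Omega$ and $|z|\le2C_1J$. The boundary point $\tilde y=(y',\gamma(y'))$ lies below $y$ and within distance $ChJ$ of $x$. By \eqref{adm},
$$hd\ \ge\ N\cdot(\tilde y-x)\ \ge\ -\frac{ChJ}{\log(1/(ChJ))}\ \ge\ -Dh$$
for a suitable constant $D$ and small $h$. So \eqref{decay} applies at all such points.

\subsection{Proof of Lemma \ref{L:ell}}
Let $\chi\in C_0^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and put
$$\Psi_x(y)=h^{1-n}\chi\Big(\frac z{C_1J}\Big)\Phi_x(z),\qquad z=\frac{y-x}h .$$
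By \eqref{jump},
$$\langle F,\Psi_x\rangle=\langle w,h^{-1}P\Psi_x\rangle-\langle f,\Psi_x\rangle,$$
and only points $y\in\Omega$ enter on the right.

Since $p(x,D_z)\Phi_x=0$, the function $h^{n-1}P\Psi_x$ consists of two kinds of terms. Those coming from the variation of the coefficients are $O(h\langle z\rangle^{-n-1})$. Those containing a derivative of the cutoff are $O(h)$ and are supported in $|z|\le2C_1J$. Both bounds follow from \eqref{decay}. Thus, for $y\in\Omega$, the kernels $h^{-1}P\Psi_x(y)$ and $\Psi_x(y)$ have profiles of size $O(hJ^{n+1})$ and $O(h)$. The second bound in \eqref{schur} gives
\begin{equation}\label{small}
\big\|\langle F,\Psi_x\rangle\big\|_{L^2(I\times V_0)}\le Ch^{1/2}\big(J^{n+1}+h^{-1/4}\big)\to0 .
\end{equation}

On the other hand, $\langle F,\Psi_x\rangle=\int\psi(y')\,\overline{\Psi_x(y',\gamma(y'))}\,dy'$. For $y\in\Gamma$ we have
$$d=\frac{\gamma(x'+hz')-\gamma(x')}h-\nabla\gamma(x')\cdot z'\to0,$$
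uniformly for $x'\in V_0$ and bounded $z'$. Hence $h^{n-1}\overline{\Psi_x}\to\check\theta(-z')$. By \eqref{decay}, the convergence is uniform after multiplication by $\langle z'\rangle^n$. Schur's test in $\R^{n-1}$ then shows that
$$\langle F,\Psi_x\rangle=\theta(hD_{x'})\psi+o(1)\quad\text{in }L^2(I\times V_0).$$
Together with \eqref{small}, this gives $\theta(hD_{x'})\psi\to0$ in $L^2(I\times V_0)$. So $\theta(\eta)\mu^\flat=0$ over $I\times V_0$, and $\mu^\flat$ vanishes near $I\times\{(x_0',\eta_0)\}$. Since the elliptic point was arbitrary, the lemma follows. \qed

\end{document}
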